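\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\mathsf{Dom}}
\newcommand{\kac}{k_{\mathrm{ac}}}
\newcommand{\Ck}{\mathfrak{C}_\kappa}
\DeclareMathOperator{\AP}{AP}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Random points in convex position in an arbitrary planar convex body:\\ Sharp asymptotics.}
\author{Claude}
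\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
Let $\PP_K(n)$ be the probability that $n$ independent uniform points of a planar convex body $K$ are in convex position. Asymptotic equivalents of $\PP_K(n)$ were known for fixed polygons. We give one for every convex body, in terms of a Gaussian integral, with an error term that is uniform in $K$. We deduce the term of order $n^{1/5}$ in $\log\PP_K(n)$ for every $K$, and a closed equivalent for smooth bodies of positive affine curvature. For the disk it reads
\[\PP_\bigcirc(n)\sim\sqrt3\,\Big(\frac{2\pi^2e^2}{n^2}\Big)^n\exp\big(-2\lambda(3\pi^4n)^{1/5}\big),\]
where $\lambda>0$ is a principal eigenvalue attached to integrated Brownian motion. This proves and sharpens a prediction of Hilhorst, Calka and Schehr. Finally, we show that Morin's equivalent for the regular $\kappa$-gon holds if and only if $\kappa=o(n^{1/6})$.

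\paragraph{Mathematics Subject Classification (2020):} Primary 52A22; 60D05
\paragraph{Keywords:} Sylvester's problem, random polygon, affine curvature, integrated Brownian motion

\section{Introduction}

Let $K\subset\RR^2$ be a convex body (a compact convex set with non-empty interior) of area $|K|$. Let $\PP_K(n)$ be the probability that $n$ i.i.d.\ uniform points of $K$ are the vertices of a convex $n$-gon. Among the convex subsets of $K$, exactly one, denoted by $\Dom(K)$, has maximal affine perimeter \cite{barany1}. Write $\AP^*(K)$ for this maximum, and define the affine invariant $R_K(n)$ by
\[\PP_K(n)=\Big(\frac{e^2\AP^*(K)^3}{4|K|\,n^2}\Big)^nR_K(n).\]
B\'ar\'any \cite{barany2} proved that $R_K(n)^{1/n}\to1$. For the regular $\kappa$-gon $\Ck$, with $\kappa$ fixed, Morin \cite{morin1} proved that
\begin{equation}\label{eq:morin}
R_{\Ck}(n)\sim C_\kappa n^{-\kappa/2},\qquad C_\kappa=\sqrt{\frac3{\Delta_\kappa}}\Big(\frac{\kappa}{2\pi}\Big)^{\kappa/2}\Big(2\sin\frac\pi\kappa\Big)^{-2\kappa},
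\end{equation}
where $\Delta_\kappa=(2+\sqrt3)^\kappa+(2-\sqrt3)^\kappa-2(-1)^\kappa$ (we have rewritten his constant). He then treated every fixed polygon in \cite{morin2}. Our aim is to remove all hypotheses on $K$, and to allow $K$ to depend on $n$.

Dilate $K$ so that $\AP^*(K)=1$, and parametrize $\partial\Dom(K)$ counterclockwise by affine arc length, as $\mathbf p(s)$ with $s\in\TT=\RR/\ZZ$. We will see in Section~\ref{sec:geo} that $\mathbf p'''=-k\,\mathbf p'$ for a finite positive measure $k$ on $\TT$, the \emph{affine curvature}. The function $w(s)=\max_{z\in K}\det(z-\mathbf p(s),\mathbf p'(s))\geq0$ measures the gap between $\Dom(K)$ and $K$. Let $E\subset\TT$ be the set of $s$ such that the outer normal at $\mathbf p(s)$ belongs to the support of the surface area measure of $K$.

With $W$ a standard Brownian motion, consider the Gaussian Markov process $(X,X')$ given by
\begin{equation}\label{eq:sde}
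\dd X=X'\dd s,\qquad \dd X'=-X\,\dd k+\dd W.
\end{equation}
Let $p$ be its transition density over $(0,1]$ and $\PP^{z\to z'}$ its bridges. Its \emph{loop measure} is $\Lambda=\int_{\RR^2}p(z,z)\,\PP^{z\to z}\,\dd z$. Set $\beta=\sqrt{6n}$ and
\begin{equation}\label{eq:G}
G_K(n)=\int F\,\dd\Lambda,\qquad F(X)=\one_{\{X\geq-\beta w/3\text{ on }E\}}\exp\Big(-\beta\int_\TT X\,\dd k\Big).
\end{equation}
Our main result is the following.

\begin{Theorem}\label{thm:main}
Uniformly over all planar convex bodies $K$,
\[R_K(n)=\sqrt3\;G_K(n)\,\big(1+O(n^{-1/100})\big).\]
\end{Theorem}

The next three theorems come from evaluating $G_K(n)$. Let $\kac$ be the density of the absolutely continuous part of $k$, and put
\[\mathcal I(K)=\int_\TT\kac(s)^{2/5}\dd s,\qquad 
\lambda=-\lim_{T\to\infty}\frac1T\log\EE\Big[e^{-\int_0^TY};\ Y>0\text{ on }[0,T]\Big],\]
where $Y(\tau)=1+\int_0^\tau W$. Proposition~\ref{prop:spec} shows that the limit exists and that $0<\lambda<\infty$.

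\begin{Theorem}\label{thm:second}
For every convex body $K$,
\[\log R_K(n)=-\lambda\,\mathcal I(K)\,(6n)^{1/5}+o(n^{1/5}).\]
Moreover, there are absolute constants $C,n_0$ such that $e^{-Cn^{1/5}}\leq R_K(n)\leq Cn^{-3/2}$ for all $K$ and all $n\geq n_0$.
\end{Theorem}

The disk and the triangle show that both exponents in these bounds are optimal.

\begin{Theorem}\label{thm:smooth}
If $\partial K$ is $C^\infty$, with positive curvature and positive affine curvature, then
\[\PP_K(n)\underset{n\to\infty}{\sim}\sqrt3\,\Big(\frac{e^2\AP(K)^3}{4|K|\,n^2}\Big)^n\exp\big(-\lambda\,\mathcal I(K)\,(6n)^{1/5}\big).\]
\end{Theorem}

There is no polynomial factor here, and the constant does not depend on $K$. For the disk $k=4\pi^2\dd s$, which gives the formula of the abstract.

\begin{Theorem}\label{thm:reg}
Let $\kappa=\kappa(n)\geq3$ satisfy $\kappa^6/n\to\alpha\in[0,\infty]$. Then
\[\frac{R_{\Ck}(n)}{C_\kappa n^{-\kappa/2}}\longrightarrow\exp\Big(-\frac{3\sqrt3-4}{16\pi^4}\,\alpha\Big).\]
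In particular, \eqref{eq:morin} holds if and only if $\kappa=o(n^{1/6})$.
\end{Theorem}

Formula \eqref{eq:allkappa} below gives an equivalent for all $\kappa(n)$.

The study of $\PP_K(n)$ starts with Sylvester's four point problem, whose extremal bodies were found by Blaschke \cite{blaschke}. Valtr \cite{valtr1,valtr2} computed $\PP_K(n)$ for parallelograms and triangles, and Marckert \cite{marckert} found a recursion for the disk. Bates and Sen \cite{bates} recently obtained the exponential rate for convex chains drawn from non-uniform densities. The work closest to ours is that of Hilhorst, Calka and Schehr \cite{hcs}. They related the disk to the random acceleration process, that is, to integrated Brownian motion, and predicted that $\log R_\bigcirc(n)\sim-2\epsilon_0(3\pi^4n)^{1/5}$ for some constant $\epsilon_0$. Their derivation relies on a scaling hypothesis and is not a mathematical proof (see also \cite{marckert}). The exponent $1/5$ and the role of this process are their discovery.

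\paragraph{Origin of the tools.} Encoding a polygon by its unordered edges is Valtr's idea. Making the edges independent by an exponential weight goes back to Sinai \cite{sinai} (see also \cite{brsz}). The weight we use is given by Petty's body \cite{petty}, whose link with maximal affine perimeter is known \cite{bp,schneider2}; we prove the version we need. Integrated Brownian motion above a wall was studied by Burkhardt \cite{burkhardt}.

\paragraph{What remains open.} We have no closed form for $\lambda$. For bodies that are neither polygons nor covered by Theorem~\ref{thm:smooth}, we evaluate $G_K(n)$ only to the precision of Theorem~\ref{thm:second}.

\paragraph{Contents of the paper.} Section~\ref{sec:geo} writes $R_K(n)$ exactly as an analogue of \eqref{eq:G} driven by a discrete noise. Section~\ref{sec:gauss} estimates $G_K(n)$. Section~\ref{sec:comp} replaces the discrete noise by white noise, which proves Theorems~\ref{thm:main} and~\ref{thm:second}. Section~\ref{sec:expl} proves Theorems~\ref{thm:smooth} and~\ref{thm:reg}. A local limit estimate is deferred to the appendix.

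\section{Geometrical aspects}\label{sec:geo}

\paragraph{Notation.} Unless stated otherwise, $c$ and $C$ are positive absolute constants that may change from line to line, and $n$ is large. We write $u=u(\theta)=(\cos\theta,\sin\theta)$, and $J$ is the rotation by $\pi/2$. A compact convex set $S$ has a support function $h_S$ and a surface area measure $\sigma_S=h_S+h_S''$. We use the following classical facts \cite{schneider}. The measures $\sigma_S$ are exactly the positive measures $\sigma$ with $\int u\,\dd\sigma=0$. The integral $\int h_S\,\dd\sigma_{S'}$ is symmetric in $(S,S')$. Finally $\AP(S)=\int f_S^{2/3}\dd\theta$, where $f_S$ is the density of the absolutely continuous part of $\sigma_S$.

\begin{Proposition}\label{prop:petty}
Let $D=\Dom(K)$. There is a convex body $M$, with support function $h>0$, such that $\sigma_D=h^{-3}\dd\theta$ and $h_K=h_D$ on $\supp\sigma_M$. In particular $\AP^*(K)=\int h^{-2}\dd\theta$.
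\end{Proposition}

\begin{proof}
The compact convex sets $M\ni0$ with $\int h_M\,\dd\sigma_K\leq1$ form a compact family. By Fatou's lemma, $\int h_M^{-2}$ attains its minimum on it. The minimizer $h=h_M$ is Lipschitz and $\int h^{-2}<\infty$, so $h>0$. It minimizes the scale invariant quantity $(\int h\,\dd\sigma_K)^2\int h^{-2}$, and we dilate $M$ so that $\int h\,\dd\sigma_K=\int h^{-2}$. Differentiating along $h+\tau h_S$ at $\tau=0^+$ gives
\[\int h_S\,\dd\sigma_K\geq\int h_S\,h^{-3}\dd\theta\]
for every compact convex $S$, with equality for $S=M$. Taking single points for $S$ gives $\int uh^{-3}=0$, so $h^{-3}\dd\theta=\sigma_{D}$ for some body $D$.

By symmetry, $\int(h_K-h_D)\,\dd\sigma\geq0$ for every positive $\sigma$ with $\int u\,\dd\sigma=0$. By the minimax theorem, $h_K-h_D\geq\langle x,u\rangle$ for some $x$, so after a translation $D\subset K$. The equality case $S=M$ then gives $h_K=h_D$ on $\supp\sigma_M$. For convex $S\subset K$, H\"older's inequality yields
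\begin{equation}\label{eq:holder}
\AP(S)\leq\Big(\int h_S\,\dd\sigma_M\Big)^{2/3}\Big(\int h^{-2}\Big)^{1/3}\leq\int h^{-2}=\AP(D).
\end{equation}
Hence $D=\Dom(K)$.
\end{proof}

\paragraph{Affine coordinates.} Assume $\AP^*(K)=1$. The polar body $M^\circ$ has area $\frac12\int h^{-2}=\frac12$, and its centroid is $0$ since $\int uh^{-3}=0$. By John's theorem, after an area preserving linear map we may and do assume that $c\leq h\leq C$. Then $\sigma_D\geq c\,\dd\theta$, so $D$ contains a disk of radius $c$. We place the origin at its center.

Define $s\in\TT$ by $\dd s=h^{-2}\dd\theta$, and put $N(s)=u/h$ and $k=h\,\sigma_M$. Derivatives are now right derivatives in $s$. Since $N'=h\,\partial_\theta u-u\,\partial_\theta h$, we have
\begin{equation}\label{eq:N}
\det(N,N')=1,\quad N''+kN=0,\quad |N|+|N'|\leq C,\quad \int N\dd s=\int N\dd k=0,
\end{equation}
and $\det\int NN^{\mathsf T}\dd s\geq c$. Also $\mathbf p'=JN$, so $s$ and $k$ are the objects of the introduction. The Blaschke--Santal\'o inequality gives $k(\TT)=4|M||M^\circ|\leq4\pi^2$.

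A \emph{noise} $\xi$ is a finite signed measure or a white noise on $\TT$. We write $\xi(\psi)=\int\psi\,\dd\xi$ and identify a function $y$ with the noise $y\,\dd s$. Set
\begin{equation}\label{eq:X}
X_\xi(s)=\int_{(0,s]}\det(N(r),N(s))\,\xi(\dd r)=\big\langle J\xi(N\one_{(0,s]}),N(s)\big\rangle.
\end{equation}
Then $X_\xi''+kX_\xi=\xi$. If $\xi(N)=0$, then $X_\xi$ is periodic and $\int X_\xi\,\dd k=\xi(1)$.

Put $H_S=h_S/h$. Summing the boundary elements of $S$ shows that $H_S=X_{h\sigma_S}+\langle x,N\rangle$ for some $x\in\RR^2$. In particular,
\begin{equation}\label{eq:HD}
H_D=X_1+\langle x_0,N\rangle\geq c.
\end{equation}
The gap $w=H_K-H_D$ vanishes on $\supp k$. Outside $E$ we have $w''=-1-kw$, so $w$ is strictly concave there, and hence positive. Thus $\supp k\subset E$. Recall also that $S\subset K$ if and only if $H_S\leq H_K$ on $E$.

For a continuous function $X$ on $\TT$, define
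\[t(X)=\int X\dd k,\qquad \Phi(X)=\int_{\RR^2}F(X+\langle x,N\rangle)\,\dd x=A(X)\,e^{-\beta t(X)}.\]
Here $A(X)$ is the area of $\{x: X+\langle x,N\rangle\geq-\beta w/3\text{ on }E\}$. It is nondecreasing in $X$.

\begin{Lemma}\label{lem:Phi}
We have $\int|\langle x,N\rangle|\,\dd k\geq c|x|$ and $\Phi(X)\leq C\,t(X)_+^2\,e^{-\beta t(X)}\leq C$.
\end{Lemma}

\begin{proof}
The integral equals $\int|\langle x,u\rangle|\,\dd\sigma_M$, which is $2|x|$ times a width of $M$. If $x$ is counted in $A(X)$, then $X+\langle x,N\rangle$ is nonnegative on $\supp k$ and has $k$-integral $t(X)$. Two such points therefore satisfy $c|x-x'|\leq2t(X)$.
\end{proof}

\paragraph{An exact formula.} We write $\EE[\delta(\xi(N))\Psi]$ for the density of $\xi(N)$ at $0$ times $\EE[\Psi\mid\xi(N)=0]$. For a discrete noise, this means integrating the joint density of the vectors $\gamma_iN(s_i)$ below over the subspace where their sum vanishes.

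\begin{Proposition}\label{prop:exact}
Let $(s_i,\gamma_i)_{i\leq n}$ be i.i.d.\ with law $\dd s\otimes\gamma e^{-\gamma}\dd\gamma$ on $\TT\times\RR_+$, and let
\begin{equation}\label{eq:xin}
\xi_n=\beta^{-1}\Big(2n\,\dd s-\sum_i\gamma_i\delta_{s_i}\Big).
\end{equation}
Then $R_K(n)=\EE\big[\delta(\xi_n(N))\,\Phi(X_{\xi_n})\big]$.
\end{Proposition}

\begin{proof}
Generic vectors $v_1,\dots,v_n$ with sum zero, sorted by direction, are the edges of a convex polygon $P(v)$, unique up to translation. Passing from the ordered vertices to one vertex and $n-1$ edges has Jacobian $1$. The $n!$ labellings of the vertices match those of the edges. Hence
\[|K|^n\PP_K(n)=\int\delta\Big(\sum v_i\Big)\,\big|\{x:x+P(v)\subset K\}\big|\,\dd v_1\cdots\dd v_n.\]
Write $v_i=\frac{\gamma_i}{2n}JN(s_i)$, so that $\dd v_i=(2n)^{-2}\gamma_i\,\dd\gamma_i\,\dd s_i$. Inserting the densities produces the factor $(2n)^{-2n}e^{\sum\gamma_i}=(e/2n)^{2n}e^{-\beta\xi_n(1)}$. Moreover $\sum v_i=-\frac3\beta J\xi_n(N)$, and $H_K-H_{P(v)}=w+\frac3\beta X_{\xi_n}$ up to a term $\langle x,N\rangle$. So the area in the integral is $(3/\beta)^2A(X_{\xi_n})$, and the factor $(3/\beta)^2$ cancels against the rescaling of $\delta$.
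\end{proof}

\section{The Gaussian loop}\label{sec:gauss}

Let $\xi=\dd W$. The solutions of \eqref{eq:sde} are $X=X_\xi+\langle x,N\rangle$. By \eqref{eq:N} and \eqref{eq:X}, the state $(X,X')(s)$ is the image of $x+J\xi(N\one_{(0,s]})$ by a linear map of determinant $1$ that is periodic in $s$. Hence $\Lambda$ is the image of $\delta(\xi(N))\,\PP(\dd\xi)\,\dd x$, and
\begin{equation}\label{eq:Gphi}
G_K(n)=\EE\big[\delta(\xi(N))\,\Phi(X_\xi)\big].
\end{equation}
The standard Gaussian variable $t(X_\xi)=\xi(1)$ is independent of $\xi(N)$. Lemma~\ref{lem:Phi} therefore gives
\begin{equation}\label{eq:upper}
G_K(n)\leq C\beta^{-3}.
\end{equation}
If $\TT$ is cut into consecutive blocks $I_1,\dots,I_m$ of the form $(a,b]$, and $F_j$ depends only on the path over $I_j$, the Markov property gives
\begin{equation}\label{eq:markov}
\int\prod_jF_j\,\dd\Lambda=\int\prod_{j=1}^mp_{I_j}(z_{j-1},z_j)\,\EE^{z_{j-1}\to z_j}[F_j]\;\dd z_1\cdots\dd z_m,\qquad z_0=z_m.
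\end{equation}

\paragraph{Rescaling a block.} Fix $T$. On a block $(a,a+\rho T]$, the process $Y(\tau)=\rho^{-3/2}X(a+\rho\tau)$ solves \eqref{eq:sde} on $[0,T]$, with $k$ replaced by a measure of mass at most $4\pi^2\rho$. By Gronwall's lemma, $(Y,Y')$ is uniformly within $C_T\,\rho\,(|z|+\sup|W|)$ of the solution for $k=0$ with the same initial state $z$ and the same noise. Thus, as $\rho\to0$, its Gaussian transition density and its bridges converge to those of integrated Brownian motion. This is locally uniform in the endpoints, and uniform in $K$ and $a$. The relevant scale is
\[\eps=\beta^{-2/5}=(6n)^{-1/5}.\]

\subsection{The transfer operator}

Let $p^0_T$ be the transition density of $(Y,Y')$ for integrated Brownian motion $Y$. For $z,z'$ in $\mathbb H=(0,\infty)\times\RR$, put
\[\mathsf p_T(z,z')=p_T^0(z,z')\,\EE^{z\to z'}\big[e^{-\int_0^TY};\ Y>0\text{ on }[0,T]\big],\]
and let $Q=[1,2]\times[0,1]$.

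\begin{Proposition}\label{prop:spec}
There are $\lambda\in(0,\infty)$ and $T_0$ such that:
\begin{itemize}
\item[(i)] $\int\mathsf p_T(z,z)\,\dd z\sim e^{-\lambda T}$ as $T\to\infty$;
\item[(ii)] $\sup_{z\in\RR^2}\EE_z[e^{-\int_0^TY};\ Y\geq0\text{ on }[0,T]]\leq Ce^{-\lambda T}$ for all $T>0$;
\item[(iii)] $\mathsf p_T>c\,e^{-\lambda T}$ on $Q\times Q$ for $T\geq T_0$.
\end{itemize}
\end{Proposition}

\begin{proof}
The kernels satisfy the Chapman--Kolmogorov equation. As $p_T^0$ is doubly stochastic, they define a contraction semigroup $P_T$ on $L^2(\mathbb H)$. They are positive, by the support of the Gaussian bridge. They are lower semicontinuous, because the event is open and the bridge depends continuously on its endpoints.

We have $\mathsf p_1\leq C$, so the $L^2$ norms of $\mathsf p_1(z,\cdot)$ and $\mathsf p_1(\cdot,z')$ are bounded. From $\int_0^1|Y|\geq c|z|-\sup_{[0,1]}|W|$ we get $P_11(z)\leq Ce^{-c|z|}$. Thus $P_11\in L^1\cap L^2$, and $P_1$ is Hilbert--Schmidt.

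We apply Jentzsch's theorem \cite[Theorem V.6.6]{schaefer} to $P_1$ and its adjoint. It states that a compact integral operator on $L^2$ with a positive kernel has a positive spectral radius, that this radius is a simple eigenvalue with a positive eigenfunction, and that all other eigenvalues have smaller modulus. Call the radius $e^{-\lambda}$ and the eigenfunctions $\varphi,\varphi^*$, with $\langle\varphi,\varphi^*\rangle=1$. Since the $P_T$ commute with $P_1$, we have $P_T\varphi=e^{-\lambda T}\varphi$, and
\[e^{\lambda T}P_T\longrightarrow\langle\cdot,\varphi^*\rangle\,\varphi\quad\text{in operator norm.}\]

Now write $P_T=P_1P_{T-2}P_1$. Taking the trace gives (i). Next,
\[P_T1(z)=\langle\mathsf p_1(z,\cdot),P_{T-2}P_11\rangle\leq Ce^{-\lambda T}.\]
This gives (ii), on replacing $Y$ by $Y+\eta$ and letting $\eta\downarrow0$. Finally $e^{\lambda(T-2)}\mathsf p_T(z,z')$ converges uniformly to $\langle\mathsf p_1(z,\cdot),\varphi\rangle\langle\varphi^*,\mathsf p_1(\cdot,z')\rangle$. This limit is positive and lower semicontinuous, which gives (iii).

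It remains to see that $\lambda>0$. The $L^1[0,1]$ distance $\zeta$ from $Y$ to the affine functions is a.s.\ positive, and its law does not depend on $z$. So $P_11\leq\EE e^{-\zeta}<1$. As $\varphi=e^\lambda P_1\varphi$ is bounded, $e^{-\lambda}\leq\EE e^{-\zeta}$.
\end{proof}

\subsection{The logarithm of $G_K(n)$}

\begin{Proposition}\label{prop:log}
For $n\geq n_0$ and all $K$, we have $G_K(n)\geq e^{-Cn^{1/5}}$. For each fixed $K$, we have $\eps\log G_K(n)\to-\lambda\mathcal I(K)$.
\end{Proposition}

\begin{proof}
{\bf Step 1: lower bound.} Fix $T\geq T_0$. Let $\mathsf p_T^\Theta$ be defined as $\mathsf p_T$, with the event $\{0<Y<\Theta\}$. These kernels are lower semicontinuous and increase to $\mathsf p_T$. By compactness, there is $\Theta=\Theta(T)$ such that $\mathsf p_T^\Theta>ce^{-\lambda T}$ on $Q\times Q$.

Let $f>0$ be continuous on $\TT$. Cut $\TT$ into $m=\lfloor(T\eps)^{-1}\int f^{2/5}\rfloor$ blocks carrying equal parts of $\int f^{2/5}$, and rescale each of them to $[0,T]$. Uniformly for $s\in I_j$, the unit of $I_j$ is $\rho_j=\eps f(s)^{-2/5}(1+o(1))$. Consider the event $\Omega$ that every rescaled path $Y_j$ starts in $Q$ and stays in $(0,\Theta)$. On $\Omega$,
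\[\beta\int_{I_j}Xf\,\dd s=(1+o(1))\int_0^TY_j\qquad\text{and}\qquad0<\beta X\leq2\Theta\,\eps^{-1}f^{-3/5}.\]
Since $\rho_{j+1}/\rho_j\to1$, the final state of $Y_j$ is within $o(1)$ of $Q$.

Apply \eqref{eq:markov} to $\one_\Omega e^{-\beta\int Xf}$. Along any sequence of bodies and blocks whose rescaled endpoints converge to $(z,z')\in Q^2$, the lower limit of the rescaled factor is at least $\mathsf p^\Theta_T(z,z')$, by the portmanteau theorem. So for large $n$, every rescaled factor is at least $ce^{-\lambda T}$. The $j$-th factor is $\rho_j^{-2}$ times its rescaled version, and $z_{j-1}$ ranges over a box of area $\rho_j^2$. Hence the integral is at least $(ce^{-\lambda T})^m$. Since $w\geq0$ and $k\leq f\dd s+(k-f\dd s)_+$, we obtain
\begin{equation}\label{eq:low}
\eps\log G_K(n)\geq-\Big(\lambda+\frac CT\Big)\int f^{2/5}\dd s-2\Theta\int f^{-3/5}\,\dd(k-f\dd s)_+
\end{equation}
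for all $K$ and $n\geq n_0(f,T)$. Taking $f=1$ and $T=T_0$ proves the first assertion.

Now fix $K$ and $\eta\in(0,1)$. Choose a continuous $f_0\geq0$ with $\|f_0-\kac\|_1\leq\eta^2$. Choose a continuous $\chi\geq0$ with $\int\chi\leq\eta^2$, equal to $1$ on a compact null set that carries all but $\eta^2$ of the singular part of $k$. For $f=f_0+\eta+\chi/\eta$, the two integrals in \eqref{eq:low} are at most $\mathcal I(K)+(3\eta)^{2/5}$ and $2\eta^{7/5}+4\pi^2\eta^{3/5}$. Let $n\to\infty$, then $\eta\to0$, then $T\to\infty$. We get $\liminf\eps\log G_K(n)\geq-\lambda\mathcal I(K)$.

\medskip\noindent{\bf Step 2: upper bound.} By Lemma~\ref{lem:Phi} and a Gaussian tail bound, the paths with $t(X)>1$ or $\|X_\xi\|_\infty>\beta$ contribute $O(e^{-c\beta})$ to $G_K(n)$. For the other paths with $F\neq0$ we have $\int|X|\dd k\leq1$. By the same lemma, their initial state has norm at most $C\beta$.

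Fix $T$ and cut $\TT$ into $m=\lfloor1/(T\eps)\rfloor$ equal blocks. Then $F\leq\prod F_j$, where
\[F_j=\one_{\{X\geq0\text{ on }I_j\cap\supp k\}}\,e^{-\beta\int_{I_j}|X|\dd k}\leq1.\]
Put $a_j=\sup_z\EE_zF_j\leq1$. Bounding the density of the last block by $C_T\eps^{-2}$ in \eqref{eq:markov}, we find
\begin{equation}\label{eq:up}
G_K(n)\leq Ce^{-c\beta}+C_T\beta^2\eps^{-2}\prod_{j<m}a_j.
\end{equation}

Let $j(s)$ be the index of the block containing $s$, and write $b=\kac(s)$. By Lebesgue's differentiation theorem, for almost every $s$ the exponent of $F_{j(s)}$ rescales to $-\int|Y|\dd\tilde k$, where $\tilde k\to b\,\dd\tau$ in total variation on $[0,T]$. Suppose $b>0$, and take nearly optimal initial states $z_n$, in rescaled units. Along a subsequence, one of two things happens.

If $|z_n|\to\infty$, we may assume that $Y/|z_n|$ tends to a nonzero affine function. Then $F_{j(s)}\to0$ a.s. If $z_n$ converges, then $Y$ tends uniformly to an integrated Brownian motion $Y^0$. Every open subinterval eventually meets $\supp\tilde k$, so $\limsup F_{j(s)}\leq\one_{\{Y^0\geq0\}}e^{-b\int Y^0}$.

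In both cases, Proposition~\ref{prop:spec}(ii) and Brownian scaling give $\limsup a_{j(s)}\leq Ce^{-\lambda b^{2/5}T}$. This bound is trivial if $b=0$. Apply Fatou's lemma to the nonpositive functions $s\mapsto\log a_{j(s)}$ in \eqref{eq:up}. We obtain $\limsup\eps\log G_K(n)\leq-\lambda\mathcal I(K)+C/T$, and we let $T\to\infty$.
\end{proof}

\section{An asymptotic result for all convex bodies}\label{sec:comp}

We now compare Proposition~\ref{prop:exact} with \eqref{eq:Gphi}. Both expectations may be as small as $e^{-Cn^{1/5}}$, so a limit theorem in distribution is not enough. We project the noise on $m$ blocks. We need $m\gg n^{1/3}$ for the projection to determine $X$ up to $o(1/\beta)$. We need $m\ll n^{2/5}$ for the projection to look Gaussian on events of probability $e^{-Cn^{1/5}}$.

\paragraph{Notation.} Set
\[m=\lfloor n^{7/20}\rfloor,\qquad\nu=n/m,\qquad L=n^{21/100},\qquad I_j=\Big(\frac{j-1}m,\frac jm\Big].\]
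A quantity is \emph{negligible} if it is $O(e^{-cL})$. By Proposition~\ref{prop:log}, such a quantity is $O(n^{-1}G_K(n))$.

Let $V$ be the $2m$-dimensional space of functions that have the form $\langle x_j,N\rangle$ on each $I_j$. Let $\Pi$ be the orthogonal projection of $L^2(\TT)$ on $V$. For a noise $\xi$, define $\Pi\xi\in V$ by $(\Pi\xi)(v)=\xi(v)$ for $v\in V$. Note that $\xi(N)=(\Pi\xi)(N)$.

On $I_j=(a,a+1/m]$, the solutions of $\zeta''+k\zeta=0$ with initial states $(1,0)$ and $(0,m)$ are $1+O(1/m)$ and $m(s-a)+O(1/m)$. They span the restriction of $V$ to $I_j$, and their Wronskian is $m$. Orthonormalize them for the probability $m\,\dd s$ on $I_j$. This gives a basis $\phi_j:I_j\to\RR^2$ such that
\begin{equation}\label{eq:phi}
|\phi_j|\leq C,\qquad\phi_j=A_jN\ \text{ with }|\det A_j|\asymp m,\qquad1-Cm^{-2}\leq|\bar\phi_j|^2\leq1,
\end{equation}
where $\bar\phi_j=m\int_{I_j}\phi_j$. The orthonormal coordinates of $y=\Pi\xi$ are $y_j=\sqrt m\,\xi(\phi_j\one_{I_j})\in\RR^2$.

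\paragraph{The Poisson noise.} Define $\xi$ by \eqref{eq:xin}, where the $(s_i,\gamma_i)$ now form a Poisson process of intensity $n\,\dd s\otimes\gamma e^{-\gamma}\dd\gamma$. Given that there are $n$ points, $\xi$ has the law of $\xi_n$. Let $l_j$ be the number of points in $I_j$. The vectors $\omega_j=(y_j,(l_j-\nu)/\sqrt\nu)$ are independent and centered, with covariance
\[\Sigma_j=\begin{pmatrix}\mathrm{Id}&d_j\\ d_j^{\mathsf T}&1\end{pmatrix},\qquad d_j=-\sqrt{2/3}\;\bar\phi_j.\]
These matrices are uniformly nondegenerate. Let $p_j$ be the density of $(y_j,l_j)$ on $\RR^2\times\{1,2,\dots\}$. Let $q_j$ be the function on $\RR^2\times\ZZ$ equal to $\nu^{-1/2}$ times the $\mathcal N(0,\Sigma_j)$ density at $\omega_j$. Its total mass is $1+O(e^{-c\nu})$.

\begin{Lemma}\label{lem:local}
The set $\{|\omega_j|>\sqrt L\}$ has negligible mass for $p_j$ and for $q_j$. On $\{|\omega_j|\leq\sqrt L\}$:
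\begin{itemize}
\item[(i)] $|\log(p_j/q_j)|\leq C(1+|\omega_j|^3)/\sqrt\nu$;
\item[(ii)] $\EE[e^{\sqrt m\,\xi(\psi)}\mid\omega_j]\leq C$ for every $\psi\perp V$ supported in $I_j$ with $|\psi|\leq1$.
\end{itemize}
\end{Lemma}

The proof is in Appendix~\ref{app}.

\subsection{Reduction to the projected noise}

\begin{Lemma}\label{lem:rem}
Let $\xi$ be the white noise conditioned on $\Pi\xi$, or the Poisson noise conditioned on values $(\omega_j)$ with $\max|\omega_j|\leq\sqrt L$. Then $\Delta=X_\xi-X_{\Pi\xi}$ satisfies
\begin{equation}\label{eq:tail}
\PP(\|\Delta\|_\infty>a)\leq Cm\,e^{-cm^{3/2}a}\qquad(a>0).
\end{equation}
Moreover $\|X_1-X_{\Pi1}\|_\infty\leq Cm^{-2}$.
\end{Lemma}

\begin{proof}
The noise $\xi-\Pi\xi$ vanishes on $V$. By \eqref{eq:X}, $\Delta$ vanishes at the ends of the blocks, and for $s\in I_j$,
\[\Delta'(s)=\xi(\psi_s),\qquad\psi_s=(\mathrm{Id}-\Pi)\big[\one_{I_j\cap(0,s]}\det(N(\cdot),N'(s))\big].\]
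The function $\psi_s$ is supported in $I_j$, orthogonal to $V$, and bounded by $C$. We have
\[m^{3/2}\sup_{I_j}|\Delta|\leq m\int_{I_j}|\sqrt m\,\xi(\psi_s)|\,\dd s.\]
Lemma~\ref{lem:local}(ii) also holds for white noise, by independence. With Jensen's inequality it gives $\EE\exp(cm^{3/2}\sup_{I_j}|\Delta|)\leq C$, and a union bound proves \eqref{eq:tail}. For $\xi=\dd s$, use $|\xi(\psi_s)|\leq C/m$.
\end{proof}

Let $\mu$ be the standard Gaussian measure on $V$ multiplied by $\delta(y(N))$. Its mass is at most $C$. Put
\[G^\flat=\int\Phi(X_y)\,\mu(\dd y),\qquad t(y)=t(X_y)=\int y\,\dd s.\]

\begin{Lemma}\label{lem:sand}
There are functions $\Phi^\pm\geq0$ such that $\Phi^-(y)\leq\EE\Phi(X_y+\Delta)\leq\Phi^+(y)$ for every $y\in V$ with $y(N)=0$ and every random continuous $\Delta$ satisfying \eqref{eq:tail}, and such that
\[\int\Phi^\pm\dd\mu=(1+O(n^{-1/50}))\,G^\flat+O(e^{-cL}).\]
Moreover $\Phi^-\leq C$, and $\Phi^-$ is negligible when $|t(y)|>L/\beta$.
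\end{Lemma}

\begin{proof}
Let $v=\Pi1$. Then $v(N)=0$, $\|v\|_2\leq1$ and $\langle y,v\rangle=t(y)$. By \eqref{eq:HD} and Lemma~\ref{lem:rem}, $X_v+\langle x_0,N\rangle\geq1/C_1$ for some constant $C_1$. Since $A$ is monotone, $\|\Delta\|_\infty\leq a$ implies
\begin{equation}\label{eq:shift}
e^{-C\beta a}\,\Phi(X_{y-C_1av})\leq\Phi(X_y+\Delta)\leq e^{C\beta a}\,\Phi(X_{y+C_1av}).
\end{equation}
For $|\eta|\leq1$, a Gaussian change of variables gives
\begin{equation}\label{eq:CM}
\int\Phi(X_{y+\eta v})\,\dd\mu=\int\Phi(X_y)\,e^{\eta t(y)-\eta^2\|v\|_2^2/2}\,\dd\mu=e^{O(|\eta|)}G^\flat+O(e^{-c\beta}).
\end{equation}
Indeed, by Lemma~\ref{lem:Phi} the range $t(y)\notin[0,1]$ contributes $O(e^{-c\beta})$.

Put $a_0=m^{-3/2}\log^2n$, so that $\beta a_0=O(n^{-1/50})$. Put $i_0=\lfloor1/(C_1a_0)\rfloor$, $\pi_1=1$, and $\pi_i=Cm\,e^{-c(i-1)\log^2n}$ for $i\geq2$. Split according to the interval $((i-1)a_0,ia_0]$ that contains $\|\Delta\|_\infty$. By \eqref{eq:tail} and \eqref{eq:shift}, we may take
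\begin{align*}
\Phi^-(y)&=(1-n^{-1})\,e^{-C\beta a_0}\,\Phi(X_{y-C_1a_0v}),\\
\Phi^+(y)&=\sum_{i=1}^{i_0}\pi_i\,e^{C\beta ia_0}\,\Phi(X_{y+C_1ia_0v})+Cm\,e^{-cm^{3/2}}.
\end{align*}
Since $\sum_i\pi_ie^{C\beta ia_0}=1+O(n^{-1/50})$, the integrals follow from \eqref{eq:CM}. The last claims follow from Lemma~\ref{lem:Phi}.
\end{proof}

Applied to white noise, these two lemmas and \eqref{eq:Gphi} give
\begin{equation}\label{eq:flat}
G^\flat=(1+O(n^{-1/50}))\,G_K(n).
\end{equation}

\subsection{The distribution of the projected noise}

Let $\mathbf P$ be the law of $(y_j,l_j)_{j\leq m}$, and let $\mathbf Q$ be the measure with density $\prod q_j$. We multiply both by $\delta(y(N))\one_{\{\sum l_j=n\}}$, and keep the same names.

\begin{Lemma}\label{lem:ratio}
There is a set $\mathcal G\subset\{\max|\omega_j|\leq\sqrt L\}$, whose complement is negligible for $\mathbf P$ and for $\mathbf Q$, on which $\prod p_j/\prod q_j=1+O(n^{-1/100})$.
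\end{Lemma}

\begin{proof}
Let $\ell_j=\log(p_j/q_j)$ on $\{|\omega_j|\leq\sqrt L\}$, and $\ell_j=0$ elsewhere. By Lemma~\ref{lem:local}, $|\ell_j|\leq CL^{3/2}/\sqrt\nu=O(n^{-1/100})$, and the integrals $\int(e^{\ell_j}-1)q_j$ and $\int(e^{-\ell_j}-1)p_j$ are negligible. Let $r_j$ denote either $p_j$ or $q_j$. Expanding the exponential gives $|\int\ell_jr_j|\leq C/\nu$.

Take $b=c_0\sqrt{\nu/L}$ with $c_0$ small. Then $b|\ell_j|\leq Cc_0(1+|\omega_j|^2)$. On $\{|\omega_j|\leq\sqrt L\}$ we have $r_j\leq Cq_j$, so $\int\ell_j^2e^{b|\ell_j|}r_j\leq C/\nu$. Hence
\[\int e^{\pm b\ell_j}r_j\leq1+Cb^2/\nu\leq1+C/L.\]
By Markov's inequality, for any set $\mathcal J$ of indices, the event $\{|\sum_{j\in\mathcal J}\ell_j|>L/b\}$ has mass at most $2e^{Cm/L-L}$ for $\prod r_j$. This is negligible, since $m=o(L^2)$. Also $L/b=O(n^{-1/100})$. Define $\mathcal G$ by excluding this event for the even indices and for the odd indices, as well as the $m$ events $\{|\omega_j|>\sqrt L\}$.

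It remains to account for the factor $\delta(y(N))$. Given the counts, one point in a block contributes to $\xi(N)$ an independent vector with density at most $m\beta^2$. So the configurations with some $l_j=0$ have $\mathbf P$-mass at most $m^2\beta^2e^{-\nu}$, and we discard them. Each excluded event does not involve at least one block. Integrate the variables of that block against $\delta(y(N))$. This costs a factor at most $m\beta^2$ for $\mathbf P$, and at most $Cm^2$ for $\mathbf Q$ by \eqref{eq:phi}. The masses thus remain negligible.
\end{proof}

\begin{Lemma}\label{lem:count}
Let $\varpi_n=e^{-n}n^n/n!$. The $y$-marginal of $\mathbf Q/\varpi_n$ is
\[\sqrt3\,(1+O(m^{-2}))\exp\big(-(1+O(m^{-2}))\,t(y)^2\big)\,\mu(\dd y).\]
\end{Lemma}

\begin{proof}
The function $q_j$ is the standard Gaussian density in $y_j$ times a normal density in $l_j$. The latter has mean $\nu+\sqrt\nu\langle d_j,y_j\rangle$ and variance $\nu(1-|d_j|^2)\geq\nu/3$.

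Let $g_1,g_2$ be normal densities with variances at least $\nu/3$. Then $l\mapsto g_1(l)g_2(x-l)$ is $(g_1*g_2)(x)$ times a normal density of variance at least $\nu/6$. By Poisson summation, its sum over $\ZZ$ is $(g_1*g_2)(x)(1+O(e^{-c\nu}))$.

By induction, the sum over $\{\sum l_j=n\}$ is $1+O(me^{-c\nu})$ times a normal density evaluated at $n$. This density has mean $n-\sqrt{2n/3}\;t(y)$ and, by \eqref{eq:phi}, variance $\frac n3(1+O(m^{-2}))$. Stirling's formula concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:second}]
By Proposition~\ref{prop:exact},
\[R_K(n)=\varpi_n^{-1}\int\EE[\Phi(X_\xi)\mid(\omega_j)]\,\dd\mathbf P.\]
As $\Phi\leq C$, we may restrict the integral to $\mathcal G$, with a negligible error. On $\mathcal G$ the integrand lies between $\Phi^-(y)$ and $\Phi^+(y)$, by Lemmas~\ref{lem:rem} and~\ref{lem:sand}. There we may also replace $\mathbf P$ by $\mathbf Q$, at the cost of a factor $1+O(n^{-1/100})$.

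For the upper bound, drop the restriction to $\mathcal G$ and apply Lemma~\ref{lem:count}, bounding the exponential by $1$. For the lower bound, dropping the restriction has a negligible cost, because $\Phi^-\leq C$. Only the range $|t(y)|\leq L/\beta$ matters, and there the exponential is $1+O(n^{-1/2})$. Thus
\[R_K(n)=\sqrt3\,(1+O(n^{-1/100}))\,G^\flat+O(e^{-cL}).\]
With \eqref{eq:flat} and the uniform lower bound of Proposition~\ref{prop:log}, this proves Theorem~\ref{thm:main}. Theorem~\ref{thm:second} then follows from Proposition~\ref{prop:log} and \eqref{eq:upper}.
\end{proof}

\section{Explicit equivalents}\label{sec:expl}

\subsection{Smooth bodies}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
In this proof, constants may depend on $K$. Put $h=f_K^{-1/3}$. The affine curvature of $\partial K$ is $h^3(h+\partial_\theta^2h)>0$, so $h$ is a support function, and \eqref{eq:holder} shows that $\Dom(K)=K$. Hence $w=0$, $E=\TT$, and $k$ is a smooth positive function. Put $T=\mathcal I(K)/\eps$. By Theorem~\ref{thm:main}, we have to show that $G_K(n)\sim e^{-\lambda T}$.

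\medskip\noindent{\bf Step 1: a change of time.} Let $a=k^{2/5}/\mathcal I(K)$. Then $\tau(s)=\int_0^sa$ is a diffeomorphism of $\TT$. Define $Y$ by $X(s)=a(s)^{-3/2}Y(\tau(s))$. Then $\beta\int X\dd k=T^{5/2}\int Y\dd\tau$. With derivatives in $\tau$, equation \eqref{eq:sde} becomes
\[\dd Y'=(b_1Y'+b_0Y)\,\dd\tau+\dd\widetilde W,\qquad b_1=2\,\frac{\dd\log a}{\dd\tau}.\]
Here $\widetilde W$ is a Brownian motion, and $b_0,b_1$ are smooth, periodic and independent of $n$. The change of state variables is linear and periodic, so it maps $\Lambda$ to the loop measure of this equation.

By Girsanov's theorem and It\^o's formula, the law of $Y$ has a density $\mathcal E$ with respect to integrated Brownian motion, given by
\[\log\mathcal E=\Big[\tfrac12b_1Y'^2+b_0YY'\Big]_0^1-\tfrac12\int_0^1b_1-\int_0^1\Big(\tfrac12b_1'Y'^2+b_0'YY'+b_0Y'^2+\tfrac12(b_1Y'+b_0Y)^2\Big).\]
This functional is continuous on $C^1[0,1]$, and the bridges depend continuously on their endpoints. So the identity passes to every bridge weighted by its transition density, and then to the loop measures. On loops the bracket vanishes, and $\int b_1=0$. Thus $|\log\mathcal E|\leq C\|Y\|_{H^1}^2$.

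Let $\Lambda_0$ be the loop measure of integrated Brownian motion on $\TT$, and let
\[\mathcal W=\one_{\{Y\geq0\}}\,e^{-T^{5/2}\int Y}\Lambda_0.\]
We have shown that $F\Lambda$ is mapped to $\mathcal E\mathcal W$. The measure $\Lambda_0$ is $(2\pi)^{-1/2}$ times the product of Lebesgue measure for $\int Y$ and the law of the periodic mean zero solution of $Y''=\xi$, where $\xi$ is white noise conditioned on $\xi(1)=0$. In particular $\{\min Y=0\}$ is a null set. By scaling and Proposition~\ref{prop:spec}(i), the mass of $\mathcal W$ is $\int\mathsf p_T(z,z)\,\dd z\sim e^{-\lambda T}$.

\medskip\noindent{\bf Step 2: $\mathcal E$ is close to $1$.} It now suffices to show that $\{\|Y\|_{H^1}^2>Cn^{-9/100}\}$ is negligible for both $F\Lambda$ and $\mathcal W$. The $H^1$ norms of $X$ and $Y$ are comparable.

Consider $F\Lambda$. By Lemma~\ref{lem:Phi} we may assume $t=t(X)\leq L/\beta$. Since $X\geq0$ and $X''+kX=\xi$, the Fourier coefficients satisfy $|\widehat X(j)|\leq Ct$ and $4\pi^2j^2|\widehat X(j)|\leq|\widehat\xi(j)|+t$. With $j_0=n^{3/20}$, this gives
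\[\|X\|_{H^1}^2\leq Cj_0^3(L/\beta)^2+CS,\qquad S=\sum_{|j|>j_0}j^{-2}|\widehat\xi(j)|^2.\]
The first term is $O(n^{-13/100})$. The conditioned noise is a centered Gaussian with covariance at most the identity. So $S$ is a Gaussian quadratic form with trace $O(1/j_0)$ and eigenvalues $O(1/j_0^2)$, and $\EE e^{cj_0^2S}\leq e^{Cj_0}$. Therefore $S\leq CL/j_0^2=Cn^{-9/100}$ outside an event of probability $e^{-L}$. This event depends only on $\xi$, and $\Phi\leq C$, so it is negligible for $F\Lambda$.

For $\mathcal W$ the argument is the same, with $t=\int Y$, $Y''=\xi$, and the product description of $\Lambda_0$ in place of Lemma~\ref{lem:Phi}.
\end{proof}

\subsection{Regular polygons}

Let $K$ be a $\kappa$-gon. Then $E=\{s_1,\dots,s_\kappa\}$ in cyclic order, and $k=\sum k_j\delta_{s_j}$. Put $I_j=(s_j,s_{j+1}]$ and $\rho_j=|I_j|$. Let $\chi_j$ be the piecewise affine function with $\chi_j(s_i)=\one_{\{i=j\}}$. Let $\Gamma$ be the Gram matrix of the $\chi_j$, and $g_\Gamma$ the $\mathcal N(0,\Gamma)$ density.

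\begin{Lemma}\label{lem:poly}
Under $\Lambda$, the vector $x=(X(s_j))_j$ has density $g_\Gamma(\eta(x))/\prod_j\rho_j$, where
\[\eta_j(x)=\frac{x_{j+1}-x_j}{\rho_j}-\frac{x_j-x_{j-1}}{\rho_{j-1}}+k_jx_j.\]
\end{Lemma}

\begin{proof}
Let $v_j=X'(s_j)$. Integrating \eqref{eq:sde} over $I_j$ gives
\[\xi(\chi_j\one_{I_j})=\frac{x_{j+1}-x_j}{\rho_j}-v_j,\qquad\xi(\chi_{j+1}\one_{I_j})=v_{j+1}+k_{j+1}x_{j+1}-\frac{x_{j+1}-x_j}{\rho_j}.\]
So $p_{I_j}$ is $1/\rho_j$ times the density of this Gaussian pair at these values. Integrating over the $v_j$ in \eqref{eq:markov} produces the density of $(\xi(\chi_j))_j$ at $\eta(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
By symmetry, $\rho_j=1/\kappa$, the $k_j$ are equal, $w=0$ on $E$, and the $N(s_j)$ are the vertices of a regular polygon. The equation $N''+kN=0$ then gives $k_j=4\kappa\sin^2(\pi/\kappa)$. Put $\theta_j=2\pi j/\kappa$. The circulant matrix $6\kappa\Gamma$ has eigenvalues $4+2\cos\theta_j$, whose product is $\Delta_\kappa$. The circulant map $\eta$ has eigenvalues $2\kappa(\cos\theta_j-\cos\theta_1)$.

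Insert Lemma~\ref{lem:poly} into \eqref{eq:G} and substitute $x_j=\mathbf e_j/(\beta k_j)$. The prefactor is
\[\kappa^\kappa(2\pi)^{-\kappa/2}(6\kappa)^{\kappa/2}\Delta_\kappa^{-1/2}(\beta k_1)^{-\kappa}=C_\kappa n^{-\kappa/2}/\sqrt3.\]
By Theorem~\ref{thm:main}, uniformly in $\kappa\geq3$,
\begin{equation}\label{eq:allkappa}
R_{\Ck}(n)=\big(1+O(n^{-1/100})\big)\,C_\kappa n^{-\kappa/2}\;\EE\exp\Big(-\frac{\kappa\,\mathbf e^{\mathsf T}\mathsf A_\kappa\mathbf e}{32\,n\sin^4(\pi/\kappa)}\Big).
\end{equation}
Here the $\mathbf e_j$ are i.i.d.\ exponential with mean $1$, and $\mathsf A_\kappa$ is the circulant matrix with eigenvalues $(2\cos\theta_j-2\cos\theta_1)^2/(4+2\cos\theta_j)\in[0,8]$.

The exponent has mean $O(\kappa^6/n)$, which settles the case $\alpha=0$. If $\alpha>0$, then $\kappa\to\infty$. The variance of $\mathbf e^{\mathsf T}\mathsf A_\kappa\mathbf e$ is $O(\kappa)$, and its mean is $\operatorname{tr}\mathsf A_\kappa+O(\kappa^{-3})$. Hence, in probability,
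\[\frac{\mathbf e^{\mathsf T}\mathsf A_\kappa\mathbf e}{\kappa}\longrightarrow\frac1{2\pi}\int_0^{2\pi}\frac{(2-2\cos\theta)^2}{4+2\cos\theta}\,\dd\theta=6\sqrt3-8.\]
Bounded convergence gives the stated limit. The last assertion follows by passing to subsequences.
\end{proof}

\begin{Remark}
For fixed $\kappa$, formula \eqref{eq:allkappa} gives a new proof of \eqref{eq:morin}. For instance $C_4=1/(32\pi^2)$, in agreement with Valtr's exact formula \cite{valtr1}.
\end{Remark}

\appendix
\section{Proof of Lemma~\ref{lem:local}}\label{app}

We use Cram\'er's change of measure, as in \cite{petrov}, and drop the index $j$. Let $(s,\gamma)$ have law $m\,\dd s\otimes\gamma e^{-\gamma}\dd\gamma$ on $I_j\times\RR_+$. Put
\[U=\big(-\gamma\phi(s)/\sqrt6,\ 1\big),\qquad U_\psi=-\gamma\psi(s)/\sqrt6.\]
Then $(\omega,\sqrt m\,\xi(\psi))$ is $\nu^{-1/2}$ times the centered sum of a Poisson$(\nu)$ number of copies of $(U,U_\psi)$, and $\Sigma=\EE UU^{\mathsf T}$. The vector $\gamma N(s)$ has density at most $m$. By \eqref{eq:phi}, the first two coordinates of $U$ therefore have a density bounded by $C$. The function $\psi$ is orthogonal to $V$, which contains a function equal to $1+O(1/m)$ on $I_j$. Hence $|\EE UU_\psi|\leq C\|\psi\|_\infty/m$.

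For $x\in\RR^3$ with $|x|\leq C\sqrt L=o(\sqrt\nu)$, put $Z=\langle x,U\rangle+U_\psi$. Then
\begin{equation}\label{eq:cum}
\log\EE e^{\langle x,\omega\rangle+\sqrt m\,\xi(\psi)}=\nu\,\EE\Big[e^{Z/\sqrt\nu}-1-\frac Z{\sqrt\nu}\Big]=\frac12\EE Z^2+O\Big(\frac{1+|x|^3}{\sqrt\nu}\Big).
\end{equation}
With $\psi=0$, Chernoff's bound gives the tail estimate for $p_j$. The one for $q_j$ is immediate.

Fix a value $\omega_0$ with $|\omega_0|\leq\sqrt L$, and take $x=\Sigma^{-1}\omega_0$. Tilt the probability by $e^{\langle x,\omega\rangle+\sqrt m\,\xi(\psi)}$. The points still form a Poisson process, whose intensity is multiplied by $e^{Z/\sqrt\nu}$ and has total mass $\nu'\asymp\nu$. Under the tilted law, $\omega$ has mean and covariance
\begin{equation}\label{eq:tilt}
\omega_0+O\Big(\frac{1+|\omega_0|^2}{\sqrt\nu}+\frac{\|\psi\|_\infty}m\Big)\qquad\text{and}\qquad\Sigma+O\Big(\frac{1+|\omega_0|}{\sqrt\nu}\Big).
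\end{equation}

Let $\widehat U(\tau)$, for $\tau=(\tau',\tau_3)\in\RR^2\times[-\pi,\pi]$, be the characteristic function of one tilted summand. This summand has a bounded third moment and a uniformly nondegenerate second moment matrix, and its first two coordinates have a bounded density. We distinguish three ranges, with $c_1$ small and $c_2$ much smaller than $c_1$.
\begin{itemize}
\item If $|\tau|\leq c_1$, then $1-\operatorname{Re}\widehat U\geq c|\tau|^2$, by Taylor's formula.
\item If $|\tau|>c_1$ and $|\tau'|\leq c_2$, then $\widehat U=e^{i\tau_3}+O(c_2)$, so $\operatorname{Re}\widehat U\leq1-c$.
\item If $|\tau'|>c_2$, then $|\widehat U|\leq1-c$, by the bounds on the density and on the moments.
\end{itemize}
Restricted to $l\geq2$, the law of the uncentered sum has Fourier transform $e^{-\nu'}(e^{\nu'\widehat U}-1-\nu'\widehat U)$. In the first two ranges this is $e^{\nu'(\widehat U-1)}+O(\nu e^{-\nu'})$. In the third it is at most $\nu'^2|\widehat U|^2e^{-c\nu'}$, and $\int|\widehat U|^2\leq C$ by Plancherel's identity. So the last two ranges contribute $O(e^{-c\nu})$ to the inversion integral. In the first range we expand $\widehat U$ to third order. It follows that $\sqrt\nu$ times the tilted density of $(y,l)$ is, uniformly for $l\geq2$, within $C/\sqrt\nu$ of the Gaussian density with the parameters \eqref{eq:tilt}. At $\omega_0$, it thus equals
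\[(2\pi)^{-3/2}(\det\Sigma)^{-1/2}\Big(1+O\Big(\frac{1+|\omega_0|^2}{\sqrt\nu}+\frac{\|\psi\|_\infty}m\Big)\Big).\]

Now undo the tilt, using \eqref{eq:cum} and $\frac12\EE Z^2-\langle x,\omega_0\rangle=-\frac12\langle\omega_0,\Sigma^{-1}\omega_0\rangle+\langle x,\EE UU_\psi\rangle+\frac12\EE U_\psi^2$. At $\omega=\omega_0$ we obtain
\[p_j\;\EE\big[e^{\sqrt m\,\xi(\psi)}\mid\omega\big]=q_j\exp\Big(\frac12\EE U_\psi^2+O\Big(\frac{1+|\omega_0|^3}{\sqrt\nu}+\frac{(1+|\omega_0|)\|\psi\|_\infty}m\Big)\Big).\]
The case $\psi=0$ is (i). Dividing the general case by it gives (ii).\qed

\end{document}
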